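# The conjectures of Tate and Bloch for surfaces of geometric genus zero in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a smooth projective surface over an algebraically closed field, with $H^2(S,\mathcal O_S)=0$ or, more generally, with $\chi(\mathcal O_S)=1-b_1/2$. We prove that the Picard number of $S$ equals $b_2$ and that the Albanese kernel of $S$ vanishes. No lifting to characteristic zero is assumed. This gives the Tate conjecture for these surfaces over finitely generated fields. It also shows that every fake projective plane, in any characteristic, has the rational Chow motive of $\mathbb P^2$.

## 1. Introduction

Let $k$ be an algebraically closed field of any characteristic. Surfaces are smooth, projective and, unless stated otherwise, connected. Chow groups and motives have rational coefficients. We write $b_i$ for the $\ell$-adic Betti numbers, $\rho$ for the Picard number, and $\equiv$ for numerical equivalence.

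We consider surfaces satisfying
$$\chi(\mathcal O_S)=1-\tfrac12 b_1(S).\tag{$*$}$$
This holds whenever $p_g=h^2(\mathcal O_S)=0$, because the Picard scheme is then smooth. In characteristic zero, $(*)$ is equivalent to $p_g=0$. In positive characteristic it also allows surfaces with nonreduced Picard scheme, such as the nonclassical Enriques and Godeaux surfaces.

**Theorem A.** *If $S$ satisfies $(*)$, then its transcendental motive $t_2(S)$, in the sense of [KMP], is zero. In particular:*

1. *$\rho(S)=b_2(S)$.*
2. *The Albanese map is an isomorphism from the integral Chow group of zero-cycles of degree zero onto $\mathrm{Alb}_S(k)$.*

The essential case is that of general type, where we prove more.

**Theorem B.** *Let $S$ be a minimal surface of general type with $b_1=0$ and $\chi(\mathcal O_S)=1$, and let $K$ be its canonical class. Then $H^2(S,\mathbb Q_\ell(1))$ is spanned by the classes of curves $C$ with $K\cdot C\le 2K^2$. Moreover,*
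$$\Delta_S=o\times S+S\times o+\sum_i e_i\times e_i^\vee\quad\text{in } CH^2(S\times S),$$
*where $o$ is a zero-cycle of degree one and $(e_i),(e_i^\vee)$ are dual bases of $NS(S)_{\mathbb Q}$.*

By a *fake projective plane* over $k$ we mean a surface with ample canonical class, $c_1^2=3c_2=9$ and $b_1=0$. This includes the definition over arbitrary fields in Kato's study [Kat] of Mumford's surface [Mu].

**Corollary C.**

1. *The Tate conjecture for divisors holds for every surface over a finitely generated field that geometrically satisfies $(*)$.*
2. *Over a finite field, such a surface has finite Brauer group. If it is fibred over a curve with smooth geometrically connected generic fibre, then the Jacobian of that fibre satisfies the Birch–Swinnerton-Dyer conjecture.*
3. *Every fake projective plane over $k$ has Chow motive $\mathbf 1\oplus\mathbb L\oplus\mathbb L^2$.*

### Earlier results

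Over $\mathbb C$, Theorem A(1) follows from Lefschetz's theorem on $(1,1)$-classes, and A(2) is Bloch's conjecture. Bloch, Kas and Lieberman [BKL] proved the latter for Kodaira dimension $\kappa<2$. It was then proved for many special families of general type; see [Ki, V1]. Barlow [Ba] studied it for Mumford's surface.

In October 2026, OpenAI [OAI] released a proof for all complex surfaces with $p_g=q=0$. Guletskii [Gu] had earlier announced a proof. By specialization, the complex theorem gives Theorem A for surfaces that lift to characteristic zero.

In positive characteristic, Bombieri and Mumford [BM] proved $\rho=b_2$ for Enriques surfaces, and Kawabe [Kaw] extended the theorem of [BKL] to all characteristics. Guletskii's announcement includes a statement in characteristic $p$, which assumes both $\rho=b_2$ and a model over $\overline{\mathbb F}_p$. The recent results on the Tate conjecture for $p_g=1$ [HYZ, GY] concern families that lift to characteristic zero.

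### What is new

The new case is that of surfaces of general type in positive characteristic, with no lifting hypothesis. To my knowledge, neither conclusion of Theorem A was known for them. Section 8 exhibits a fake projective plane in characteristic two that does not lift. Over $\mathbb C$, our argument is another proof of the theorem of [OAI], which we do not use.

The strategy of obtaining a relation for the diagonal by virtual localization on a space of rank two sheaves is due to [OAI]. So is the idea of reading off its coefficient by running the recursion of [EGL] in Chow groups, a technique that also appears in [V3]. I know [OAI] through the accounts cited with it. The localization is related to Mochizuki's formula [Mo].

Without Hodge theory, we cannot assume that any divisor class other than $K$ exists. We therefore choose all numerical data in terms of $K$, and work on a high power of $S$ instead of $S\times S$. Put $j=K^2+2$. After applying the transcendental projector to each factor of $S^{2j}$, only two kinds of fixed loci contribute. Lehn's formula for Segre classes evaluates the harder one. The outcome is
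$$2\tau^2\,\Pi_j=0.$$
Here $\tau$ is the order of the finite group scheme of numerically trivial line bundles, and $\Pi_j$ is the symmetrized $j$-th power of the projector. Taking partial traces shows that the projector vanishes. Thus one identity both produces the divisors and controls the zero-cycles.

## 2. Reduction to one identity

In Sections 2–6, $S$ is as in Theorem B. Thus $K$ is nef and $d:=K^2\ge1$.

Since $b_1=0$, the numerically trivial line bundles form a finite group scheme. Let $\tau$ be its order, and let $\nu$ be the order of its identity component $\mathrm{Pic}^0$. In particular, numerically trivial divisors vanish in $CH^1(S)$.

Let $\Lambda\subset CH^1(S)$ be the span of the curves $C$ with $K\cdot C\le2d$. It contains $K$, since $2K$ is effective by Riemann–Roch. By the Hodge index theorem, the intersection form on $\Lambda$ is nondegenerate. Choose dual bases $(e_i),(e_i^\vee)$ of $\Lambda$, and put
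$$o=\frac1d\,c_1(K)^2\in CH^2(S),\qquad \pi=\Delta-o\times S-S\times o-\sum_i e_i\times e_i^\vee .$$
The correspondence $\pi$ is symmetric and idempotent. It annihilates $[S]$, $\Lambda$ and $o$. Its trace is
$$\delta:=\deg(\pi\cdot\Delta)=b_2-\dim\Lambda\ge0 .$$

Let $\pi_{ab}$ denote the pullback of $\pi$ from the factors $a,b$ of a power of $S$. Define
$$\Pi_j=\sum_{\mathfrak p}\ \prod_{\{a,b\}\in\mathfrak p}\pi_{ab}\ \in CH^{2j}(S^{2j}),$$
where $\mathfrak p$ runs over the partitions of $\{1,\dots,2j\}$ into pairs.

**Lemma 1.** *If $\Pi_j=0$ for some $j\ge1$, then Theorem B holds for $S$.*

*Proof.* Suppose $j\ge2$. Intersect $\Pi_j$ with the diagonal of the last two factors and push forward to $S^{2j-2}$.

The pairings containing $\{2j-1,2j\}$ contribute $\delta\,\Pi_{j-1}$. In any other pairing, $\pi_{a,2j-1}\pi_{b,2j}$ becomes $\pi_{ab}$, because $\pi\circ\pi=\pi$. Each pairing of $2j-2$ elements arises in this way $2j-2$ times. The result is therefore $(\delta+2j-2)\Pi_{j-1}$.

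This coefficient is positive, so descending induction gives $\pi=\Pi_1=0$. Hence $\delta=0$, that is, $\dim\Lambda=b_2$. ∎

We use the following notation. Let $Y$ be smooth and projective, and let $\theta\in CH^*(Y\times S)$. Write $\theta^\pi$ for the result of applying $\pi$ to the second factor. Write $\theta_l$ for the pullback of $\theta$ to $Y\times S^m$ through the $l$-th copy of $S$, and $\mathrm{pr}$ for the projection to $S^m$. For $\gamma\in CH^*(Y)$, base change and the projection formula give
$$\pi^{\otimes m}\,\mathrm{pr}_*\Big(\gamma\prod_{l=1}^m\theta_l\Big)=\mathrm{pr}_*\Big(\gamma\prod_{l=1}^m\theta^\pi_l\Big).\tag{1}$$

## 3. Segre classes on Hilbert schemes

Let $X$ be any surface, possibly disconnected, and let $M$ be a line bundle on $X$. The Hilbert scheme $X^{[n]}$ is smooth of dimension $2n$, and the reduced subschemes are dense in it. Let $\mathcal Z\subset X^{[n]}\times X$ be the universal subscheme and $I_n$ its ideal sheaf, so that $c_2(I_n)=[\mathcal Z]$. Let $M^{[n]}$ be the tautological bundle, with fibre $H^0(M|_Z)$. We write $s=1/c$ for the total Segre class, and put
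$$G_{n,i,m}=\mathrm{pr}_*\Big(s_i(M^{[n]})\prod_{l=1}^m[\mathcal Z]_l\Big)\in CH^{i+2m-2n}(X^m).$$

A *diagram* is a partition of $\{1,\dots,m\}$ together with a monomial in $c_1(M),K_X,c_2(X)$ for each block. Its class on $X^m$ is obtained by pushing each monomial forward along the small diagonal of its block and taking the exterior product.

**Lemma 2.** *The class $G_{n,i,m}$ is a linear combination of diagram classes of codimension $i+2m-2n$. The coefficients are rational polynomials in the four numbers $M^2$, $M\cdot K_X$, $K_X^2$, $\deg c_2(X)$. The expression can be chosen independently of $k$, $X$ and $M$.*

*Proof.* We give the recursion of [EGL] in a form valid in every characteristic.

Choose a resolution $0\to A\to B\to I_{n-1}\to0$ by vector bundles on $X^{[n-1]}\times X$. Let
$$\sigma:Y=\mathrm{Proj}\,\mathrm{Sym}\,I_{n-1}\longrightarrow X^{[n-1]}\times X.$$
The scheme $Y$ is the zero scheme of $A\to\mathcal O(1)$ in $\mathrm{Proj}\,\mathrm{Sym}\,B$. It therefore carries a localized Euler class $[Y]'$ of dimension $2n$, and
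$$\sigma_*\big(c_1(\mathcal O(1))^a\cap[Y]'\big)=(-1)^ac_a(-I_{n-1}).\tag{2}$$

On $Y\times X$ there is a tautological surjection $I_{n-1}\to\mathcal O(1)\otimes\mathcal O_\Delta$. Its kernel is a flat family of ideals of colength $n$, and so defines $\psi:Y\to X^{[n]}$. Over the locus of reduced subschemes, $\psi$ is finite étale of degree $n$ and $[Y]'$ is the fundamental class. Thus $\psi_*[Y]'=n[X^{[n]}]$. In $K$-theory,
$$\psi^*I_n=I_{n-1}-\mathcal O(1)\otimes\mathcal O_\Delta,\qquad \psi^*M^{[n]}=M^{[n-1]}+\mathcal O(1)\otimes M.\tag{3}$$

Consider a polynomial on $X^{[n]}\times X^m$ in the Chern classes of $M^{[n]}$ and of the various pullbacks of $I_n$, $\mathcal O_\Delta$ and $M$. By (2) and (3), its pushforward to $X^m$ equals that of a polynomial of the same kind on $X^{[n-1]}\times X^{m+1}$, obtained by a universal rule. After $n$ steps we reach $X^{n+m}$.

The formulas $\mathrm{ch}(\mathcal O_\Delta)=\Delta_*\mathrm{td}(X)^{-1}$ and $\Delta^2=\Delta_*c_2(X)$ express the resulting polynomial in diagram classes. Now push forward along the $n$ auxiliary factors. A block consisting entirely of auxiliary indices contributes zero or one of the four numbers. Every other block loses its auxiliary indices. ∎

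We need two published results about complex surfaces.

**Lehn's formula** (conjectured in [Le], proved in [V2, MOP]). Put $\chi=(K_X^2+\deg c_2(X))/12$ and
$$a=M\cdot K_X-2K_X^2,\qquad b=(M-K_X)^2+3\chi,\qquad c=\tfrac12M\cdot(M-K_X)+\chi .$$
With $q=1-6w+6w^2$ and $z=w(1-w)(1-2w)^4q^{-3}$, one has
$$U_0(z):=\sum_nz^n\int_{X^{[n]}}s_{2n}(M^{[n]})=(1-w)^a(1-2w)^bq^{-c}.$$

**Global generation** ([V2, §2]). Let $X$ be a K3 surface with $\mathrm{Pic}\,X=\mathbb ZM$, where $M$ is ample and $M^2=2g-2$. If $g>2n-2$, then $M^{[n]}$ is generated by $H^0(X,M)$.

**Proposition 3.** *Let $M$ be a line bundle on $S$ with class in $\Lambda$, and let $0\le j\le n$. Then*
$$\pi^{\otimes2j}G_{n,2n-2j,2j}=u_{n,j}\,\Pi_j,$$
*where $u_{n,j}$ is the coefficient of $w^{n-j}$ in*
$$(1-w)^{a+j-n-1}(1-2w)^{b-4n+2j-1}\,q^{\,3n-2j-1-c}.\tag{4}$$

*Proof.* Symmetrize the universal expression of Lemma 2 over the $2j$ factors. Define the polynomial $u_{n,j}$ to be the common coefficient of the diagrams that consist of pairs, each with monomial $1$.

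A block of size $v$ with a monomial of degree $e$ has codimension $2v-2+e$. The projector kills the blocks with $(v,e)=(1,0)$ or $(1,1)$. Every other block has codimension at least $v$, with equality only for $(2,0)$. Since the total codimension is $2j$, only the pairings survive. This proves the identity.

It remains to compute the universal polynomial $u_{n,j}$, and we may do so over $\mathbb C$.

*Step 1: multiplicativity.* Let $X$ be a complex surface and let $\alpha\in H^2(X,\mathbb C)$ satisfy $\alpha\cdot M=\alpha\cdot K_X=0$. Let $\mu(\alpha)\in H^2(X^{[n]},\mathbb C)$ be its image under the correspondence $[\mathcal Z]$. Pair Lemma 2 with $\alpha^{\otimes m}$. Again only the pairings survive, and so
$$U(z):=\sum_nz^n\int_{X^{[n]}}s(M^{[n]})\,e^{\mu(\alpha)}=\sum_{n,j}u_{n,j}\,z^n\,\frac{(\alpha^2/2)^j}{j!}.$$

Under disjoint unions, $U$ is multiplicative and the five numbers $M^2$, $M\cdot K_X$, $K_X^2$, $\deg c_2$, $\alpha^2$ are additive. The quintuples that occur are Zariski dense in $\mathbb C^5$. To see this, blow up $C\times\mathbb P^1$ in at least four points, take $M=xE_1+yE_2$ and $\alpha=\lambda(E_3-E_4)$, and vary the genus of $C$, the number of points, and $x,y,\lambda$.

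Each coefficient of $\log U$ is therefore an additive polynomial in the five numbers, hence linear. Thus $U=U_0\exp(\alpha^2T/2)$ for a universal series $T(z)$. Equivalently,
$$\sum_nu_{n,j}z^n=T^jU_0.\tag{5}$$
The cases $n=0,1$ give $T=z+O(z^2)$.

*Step 2: equations for $T$.* For $n\ge2$, take a K3 surface with $\mathrm{Pic}\,X=\mathbb ZM$ and $M^2=6n-10$. We claim that $u_{n,1}=0$ for this surface.

If $n\ge3$, then $M^{[n]}$ is a quotient of a trivial bundle of rank $3n-3$. The kernel has rank $2n-3$ and total Chern class $s(M^{[n]})$. Hence $s_{2n-2}(M^{[n]})=0$.

If $n=2$, pull back to the blow-up of $X\times X$ along the diagonal, a double cover of $X^{[2]}$ with exceptional divisor $E$. There $M^{[2]}$ has Chern roots $M_1$ and $M_2-E$, and $\mu(\alpha)=\alpha_1+\alpha_2$. Since $E^2$ pushes forward to $-\Delta$, we get
$$\int_{X^{[2]}} s_2(M^{[2]})\,\mu(\alpha)^2=(M^2-2)\,\alpha^2=0.$$

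This proves the claim. By (5), these vanishings determine all the remaining coefficients of $T$ recursively.

*Step 3: the solution.* Put $\widetilde T=w(1-w)(1-2w)^2q^{-2}=z+O(z^2)$. One has $dz=(1-2w)^3q^{-4}\,dw$. Changing variables in $\mathrm{Res}\,z^{-n-1}\widetilde T^jU_0\,dz$ shows that the coefficient of $z^n$ in $\widetilde T^jU_0$ is the coefficient of $w^{n-j}$ in (4).

For the K3 surface of Step 2 we have $(a,b,c)=(0,6n-4,3n-3)$. With $j=1$ and $v=w(1-w)$, the residue becomes
$$\mathrm{Res}_{v=0}\ v^{-n}(1-4v)^{n-2}\,dv=0 .$$
So $\widetilde T$ satisfies the same recursion as $T$, and $T=\widetilde T$. ∎

**Corollary 4.** *One has $u_{j,j}=1$. If $M\equiv5K$, $n=4d+2$ and $j=d+2$, then also $u_{n,j}=1$.*

*Proof.* The first assertion is immediate from (4). In the second case, $(a,b,c)=(3d,16d+3,10d+1)$, and (4) equals $(1-2w)^{2d-2}/(1-w)$. Since $3d\ge 2d-2\ge0$, the coefficient of $w^{3d}$ is $(1-2)^{2d-2}=1$. ∎

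## 4. Moduli of pairs

We use the following facts about virtual classes, valid over any field. We write $e$ for the Euler class.

**(V1)** A quasi-smooth derived scheme with projective truncation $Y$ has a virtual class $[Y]^{\rm vir}$, whose dimension is the rank of its tangent complex $T^{\rm vir}$ [BF, STV]. Virtual classes are compatible with products. The virtual class of the derived zero locus of a section of a vector bundle $W$ pushes forward to $e(W)\cap[Y]^{\rm vir}$.

**(V2)** The class $[Y]^{\rm vir}$ is the component of that dimension in $c(T^{\rm vir})^{-1}\cap c_F(Y)$, where $c_F$ is Fulton's canonical class [Si]. So it depends only on the scheme $Y$ and the class of $T^{\rm vir}$ in $K^0(Y_{\rm red})$.

**(V3)** Suppose $\mathbb G_m$ acts, with equivariant parameter $t$. The fixed locus $\iota:Y^{\mathbb G_m}\to Y$ has a virtual class defined by the fixed part of $T^{\rm vir}$. If $N^{\rm vir}$ is the moving part, then after inverting $t$,
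$$[Y]^{\rm vir}=\iota_*\big(e(N^{\rm vir})^{-1}\cap[Y^{\mathbb G_m}]^{\rm vir}\big).$$
This is due to [GP] over $\mathbb C$ and to [AKLPR, Corollary B] over any field.

Let $V=k^r$, where $r=1$ or $2$. A *pair* is a torsion-free sheaf $F$ of rank $r$ on $S$ with an injection $V\otimes\mathcal O_S\to F$. Pairs are examples of Kollár's husks [Ko].

The derived stack of coherent sheaves on $S$ has tangent complex $R\mathrm{Hom}(F,F)[1]$; see [TV]. Pairs form an open substack of the total space of the perfect complex $R\mathrm{Hom}(V\otimes\mathcal O,F)$ over it. Writing $Q=F/(V\otimes\mathcal O)$, its tangent complex is
$$T^{\rm vir}=\mathrm{Cone}\big(R\mathrm{Hom}(F,F)\to R\mathrm{Hom}(V\otimes\mathcal O,F)\big)=R\mathrm{Hom}(Q,F)[1].\tag{6}$$
Since $Q$ is torsion, $\mathrm{Hom}(Q,F)=0$. Hence pairs have no nontrivial automorphisms, and (6) has amplitude $[0,1]$. The derived moduli space is therefore quasi-smooth, and $GL(V)$ acts on it.

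**Lemma 5.** *Pairs with fixed numerical Chern classes are represented by a projective scheme. For $r=1$, it parametrizes an effective divisor $C$, possibly empty, and a finite subscheme $Z\subset C$, with $F=I_Z(C)$.*

*Proof.* Let $F$ be a flat family of torsion-free sheaves over a noetherian base $B$. It is perfect, so it has a determinant. It is locally free on an open set $U\subset B\times S$ whose complement is finite in each fibre. By depth, every map from $F|_U$ to the restriction of a vector bundle extends uniquely over $B\times S$.

For $r=1$, this gives a fibrewise injective map $F\to\det F$. Its cokernel is flat over $B$, so $F=I_Z\otimes\det F$ with $Z$ finite and flat. The section cuts out a relative Cartier divisor containing $Z$. This proves the description, and projectivity follows.

For $r=2$, put $E=F\otimes(\det F)^{-1}$. The adjugate of $\mathcal O^2\to F$ on $U$ extends to a fibrewise injective map $i:E\to\mathcal O^2$. This is a $B$-point of a Quot scheme of torsion quotients of $\mathcal O^2$.

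Conversely, given such an $i$, put $F=E\otimes(\det E)^{-1}$. On $U$ we have $i\circ\mathrm{adj}(i)=\det(i)\cdot\mathrm{id}$. So the adjugate of $i$ extends to a map $\mathcal O^2\to F$ exactly when the composite
$$(\det E)^{\oplus2}\xrightarrow{\ \det i\ }\mathcal O^2\longrightarrow\mathrm{coker}(i)$$
vanishes, and the extension is then unique. This is a closed condition on $B$, because the cokernel is flat over $B$ and $S$ is projective. The two constructions are mutually inverse. Thus the functor of pairs is a closed subscheme of the Quot scheme. ∎

Let $P(L,m)$ be the space of rank one pairs whose closed points have $C\in|L|$ and $Z$ of length $m$. Put $\mathrm{Div}_L=P(L,0)$. Since the Picard scheme has dimension zero, these spaces are open and closed in the moduli of pairs, and $(\mathrm{Div}_L)_{\rm red}=|L|$.

On $|L|$, the virtual tangent class of $\mathrm{Div}_L$ is $\chi(L)\,\mathcal O(1)-\mathcal O$. We can therefore define a number $\mathrm{sw}(L)$ by
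$$[\mathrm{Div}_L]^{\rm vir}=\mathrm{sw}(L)\,[\mathbb P^{\chi(L)-1}],$$
where $\mathbb P^{\chi(L)-1}\subset|L|$ is a linear subspace. If there is no such subspace, the virtual class vanishes and we put $\mathrm{sw}(L)=0$. In particular, $\mathrm{sw}(L)\ne0$ forces $L$ to be effective with $\chi(L)\ge1$.

**Lemma 6** (compare [KoT]). *The pushforward of $[P(L,m)]^{\rm vir}$ to $\mathrm{Div}_L\times S^{[m]}$ is*
$$\mathrm{sw}(L)\ e\big(L^{[m]}\otimes\mathcal O(1)\big)\cap[\mathbb P^{\chi(L)-1}\times S^{[m]}].$$

*Proof.* Let $\mathcal C$ be the universal divisor. The scheme $P(L,m)$ is the zero scheme of the tautological section of $\mathcal O(\mathcal C)^{[m]}$.

In rank one the trace splits off $R\Gamma(\mathcal O_S)$ from $R\mathrm{Hom}(I_Z,I_Z)$ in every characteristic, with complement $T_{S^{[m]}}[-1]$. Hence (6) has class
$$T^{\rm vir}_{\mathrm{Div}_L}+T_{S^{[m]}}-\mathcal O(\mathcal C)^{[m]}.$$
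This is also the tangent class of the derived zero locus of that section. Apply (V2) and (V1). ∎

## 5. The multiplicities

The next result is a version, for finite Picard schemes, of the wall-crossing formula of [DKO]. Part (c) is immediate when $p_g=0$.

**Proposition 7.**

- (a) $\mathrm{sw}(\mathcal O)=1$.
- (b) *If $H^2(L)=0$ and $\chi(L)\ge1$, then $\mathrm{sw}(L)=\nu$.*
- (c) $\mathrm{sw}(K)=\nu-1$.

*Consequently,*
$$\sum_{L\equiv K}\mathrm{sw}(L)=\tau-1,\qquad\sum_{L\equiv mK}\mathrm{sw}(L)=\tau\quad(m\ge2).\tag{7}$$

*Proof.* (a) The space $\mathrm{Div}_{\mathcal O}$ has one point, at which (6) vanishes.

(b) Write $\mathrm{Pic}^0=\mathrm{Spec}\,A$, and let $\mathcal P$ be the Poincaré bundle. As a finite connected group scheme, $\mathrm{Spec}\,A$ is a complete intersection. It has length $\nu$ and embedding dimension $g:=h^1(\mathcal O_S)=h^2(\mathcal O_S)$.

The minimal complex representing $R\Gamma(L\otimes\mathcal P)$ is $A^{h^0(L)}\to A^{h^1(L)}$. So $\mathrm{Div}_L$ is the zero scheme of a section of $\mathcal O(1)^{\oplus h^1(L)}$ on $\mathrm{Spec}\,A\times|L|$. This presentation has virtual tangent class $\chi(L)\mathcal O(1)-\mathcal O$. By (V2), $\mathrm{sw}(L)=\nu$.

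(c) If $g=0$, then $|K|$ is empty and $\nu=1$. Assume $g\ge1$. The minimal complex representing $R\Gamma(\mathcal P)$ has the form
$$A\xrightarrow{\ x\ }A^g\xrightarrow{\ \phi\ }A^g .$$
The zero scheme of the column vector $x$ is $\mathrm{Div}_{\mathcal O}$, a reduced point. Its entries therefore minimally generate the maximal ideal of $A$. Write $A=R/I$, where $R=k[x_1,\dots,x_g]$, $\mathfrak m=(x_1,\dots,x_g)$ and $I\subset\mathfrak m^2$. Lift $\phi$ to a matrix $\Phi$ over $R$.

*Claim: the entries of $\Phi x$ generate $I$ near the origin.*

Put $I'=(\Phi x)+\mathfrak mI\subset I$. Lift the transition functions of $\mathcal P$ to $R/I'$. This lifts the Čech differential. The square of the lifted differential induces a map
$$H^0(\mathcal O_S)\to H^2(\mathcal O_S)\otimes I/I',$$
which sends $1$, up to sign, to the obstruction to extending $\mathcal P$.

This map does not depend on how the differential is lifted. Over $A$, the Čech complex is the direct sum of the minimal complex and a contractible complex. The map can thus be computed using $x$ and $\Phi$, and it equals $\Phi x\bmod I'$, which is zero.

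So $\mathcal P$ extends to $R/I'$. By universality, $R/I'\to A$ has a section. The section is surjective, because it is surjective on cotangent spaces. Hence $I'=I$, and Nakayama's lemma proves the claim.

By Serre duality, $R\Gamma(K\otimes\mathcal P^{-1})$ is represented by the transposed complex. Writing $y$ for a row vector of homogeneous coordinates, we get
$$\mathrm{Div}_K=\{y\phi=0\}\subset\mathrm{Spec}\,A\times\mathbb P^{g-1}.$$
On $\mathbb A^g\times\mathbb P^{g-1}$, define a vector bundle of rank $2g-1$ by
$$W=\ker\big(\mathcal O^g\oplus\mathcal O(1)^g\to\mathcal O(1)\big),\qquad(u,v)\mapsto yu-vx .$$
For $\epsilon\in\mathbb A^1$ it has the section
$$\sigma_\epsilon=\big((\Phi+\epsilon)x,\ y(\Phi+\epsilon)\big).$$
By the claim, the part of the zero scheme of $\sigma_0$ supported over $x=0$ is open and closed, and equals $\mathrm{Div}_K$. This presentation has virtual tangent class $\mathcal O(1)-\mathcal O$. By (V2), this part contributes $\mathrm{sw}(K)$ to the degree of the localized Euler class of $\sigma_0$.

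We may add $\mathrm{diag}(x_1^N,\dots,x_g^N)$ to $\Phi$, with $N$ large. Then the schemes $Y_\epsilon=\{(\Phi+\epsilon)x=0\}\subset\mathbb A^g$ form a finite flat family over $\mathbb A^1$, of degree $D=(N+1)^g$. The zero schemes of the $\sigma_\epsilon$ form a proper family. So the degree of the localized Euler class is independent of $\epsilon$.

Over $x\ne0$, the bundle $W$ is an extension of $\mathcal O^g$ by $\mathcal O(1)\otimes x^\perp$, where $x^\perp$ has rank $g-1$. The Euler class of this subbundle has degree one on each fibre $\mathbb P^{g-1}$. The locus $x\neq0$ therefore contributes the length of $Y_\epsilon\setminus\{0\}$.

For $\epsilon=0$, the total degree is thus $\mathrm{sw}(K)+D-\nu$. For $\epsilon\ne0$, the matrix $\Phi(0)+\epsilon=\epsilon\cdot\mathrm{id}$ is invertible. Then $Y_\epsilon$ is reduced at the origin and $\sigma_\epsilon$ has no zero above it, so the total degree is $D-1$. This proves (c).

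Finally, each numerical class contains $\tau/\nu$ line bundles. Every $L\equiv mK$ with $m\ge1$, other than $K$ itself, satisfies the hypotheses of (b). This gives (7). ∎

## 6. Proof of Theorem B

Put
$$n=4d+2,\qquad j=d+2 .$$
Let $\mathcal M$ be the space of rank two pairs with $c_1(F)\equiv4K$ and $\deg c_2(F)=n$, and let $\mathcal F$ be its universal sheaf. Riemann–Roch gives $\chi(F)=2d$ and $\chi(F,F)=-4$. So $\mathcal M$ has virtual dimension $4d+4$.

Let $\mathbb G_m$ act through $V=k\oplus\mathfrak t$, where $\mathfrak t$ is the character with first Chern class $t$. Consider the equivariant class
$$\Psi=\pi^{\otimes2j}\,\mathrm{pr}_*\Big(\prod_{l=1}^{2j}c_2(\mathcal F)_l\cap\big([\mathcal M]^{\rm vir}\times[S^{2j}]\big)\Big)\in CH^*(S^{2j})[t].$$
It is a polynomial in $t$ because $\mathcal M$ is projective. It is homogeneous of total degree $4j-(4d+4)=4$. Its component in $CH^{2j}(S^{2j})$ would carry the power $t^{4-2j}=t^{-2d}$, so **that component is zero**. We now compute the same component by (V3).

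### The fixed loci

A family of pairs is fixed exactly when the action on $V$ extends to $F$. Since the fibres of $F$ are torsion-free and generically equal to $V\otimes\mathcal O$, only the two weights of $V$ occur. The fixed scheme is therefore the disjoint union of the products
$$P(L_1,n_1)\times P(L_2,n_2),\qquad L_1+L_2\equiv4K,\quad n_1+n_2+L_1\cdot L_2=n .$$

Over the reduced linear systems we have $\mathcal F=\mathcal F_1\oplus\mathcal F_2$, with
$$\mathcal F_1=I_{\mathcal Z_1}\otimes L_1\otimes\mathcal O_{|L_1|}(1),\qquad\mathcal F_2=I_{\mathcal Z_2}\otimes L_2\otimes\mathcal O_{|L_2|}(1)\otimes\mathfrak t .$$
The fixed part of (6) is the sum of the two rank one tangent complexes. By (V2), the virtual class of the fixed locus is the product of the virtual classes of the two factors. The moving part is
$$N^{\rm vir}=R\Gamma(\mathcal F_1)\otimes\mathfrak t^{-1}+R\Gamma(\mathcal F_2)-R\mathrm{Hom}(\mathcal F_1,\mathcal F_2)-R\mathrm{Hom}(\mathcal F_2,\mathcal F_1).\tag{8}$$

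All these classes are defined on the ambient product of divisor schemes and Hilbert schemes. By Lemma 6, the contribution of the fixed locus is $\mathrm{sw}(L_1)\,\mathrm{sw}(L_2)$ times a pushforward along the smooth variety
$$\mathbb P^{\chi(L_1)-1}\times\mathbb P^{\chi(L_2)-1}\times S^{[n_1]}\times S^{[n_2]}.$$
Let $h_1,h_2$ be the hyperplane classes of the first two factors.

### Which fixed loci contribute

We may assume that both $L_i$ are effective and satisfy $\chi(L_i)\ge1$. One of them has canonical degree at most $2d$, so both lie in $\Lambda$. We have
$$c_2(\mathcal F)=[\mathcal Z_1]+[\mathcal Z_2]+(h_1+L_1)(h_2+t+L_2).$$
Since $\pi$ kills $[S]$ and $\Lambda$,
$$c_2(\mathcal F)^\pi=[\mathcal Z_1]^\pi+[\mathcal Z_2]^\pi+\pi_*\big(c_1(L_1)c_1(L_2)\big).\tag{9}$$

This is a codimension two class pulled back from $S^{[n_1]}\times S^{[n_2]}\times S$, and it does not involve $t$. Use (1), and integrate over the projective spaces first. The contribution then lies in codimension at least $4j-2(n_1+n_2)$ on $S^{2j}$. A contribution to $CH^{2j}$ thus requires $n_1+n_2\ge j$, that is,
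$$L_1\cdot L_2\le3d .\tag{10}$$

Suppose that $y:=K\cdot L_1\le2d$. The inequality $\chi(L_1)\ge1$ and the Hodge index theorem give
$$0\le y\le L_1^2\le y^2/d .$$
If $y=0$, then $L_1$ is effective and numerically trivial, so $L_1=\mathcal O$. Otherwise $d\le y\le2d$, and
$$L_1\cdot L_2=4y-L_1^2\ge4y-y^2/d\ge3d .$$
Equality forces $y=L_1^2=d$, and hence $L_1\equiv K$.

Up to exchanging the indices, (10) leaves two cases. In both, $c_1(L_1)c_1(L_2)$ is a multiple of $o$, so the last term of (9) vanishes. Put
$$h=h_2,\qquad \mathcal L=\mathcal O_{|L_2|}(1)\otimes\mathfrak t,\qquad x=c_1(\mathcal L)=t+h.$$

### Case 1: $L_1=\mathcal O$ and $L_2\equiv4K$

Here $n_1=0$, since the empty divisor contains no points. So $n_2=n$, and we integrate over $\mathbb P^{6d}\times S^{[n]}$.

Put $M=K\otimes L_2$, so that $\chi(M)=10d+1$. The two middle terms of (8) cancel, and Serre duality gives
$$N^{\rm vir}=\mathfrak t^{-1}-\Big(\mathcal L\otimes\big(\mathcal O^{10d+1}-M^{[n]}\big)\Big)^\vee .$$
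The class in parentheses has odd rank $6d-1$. Hence
$$\frac1{e(N^{\rm vir})}=\frac1t\sum_is_i(M^{[n]})\,x^{6d-1-i}.$$
Lemma 6 supplies the further factor $\sum_r c_r(L_2^{[n]})\,h^{n-r}$.

Only terms with $i+r=2n-2j=6d$ contribute to $CH^{2j}$. For such a term, the integral over projective space is
$$\frac1t\int_{\mathbb P^{6d}}h^{n-r}(t+h)^{r-1}=\frac1t\cdot\big(\text{coefficient of }h^{2d-2+r}\text{ in }(t+h)^{r-1}\big).$$
For $r\ge1$ this vanishes, since $2d-2+r>r-1$. For $r=0$ it equals $t^{-2d}$. By Proposition 3 and Corollary 4, the contribution is
$$\mathrm{sw}(L_2)\,t^{-2d}\,\pi^{\otimes2j}G_{n,2n-2j,2j}=\mathrm{sw}(L_2)\,t^{-2d}\,\Pi_j .\tag{11}$$

### Case 2: $L_1\equiv K$ and $L_2\equiv3K$

Here $n_1+n_2=j$, and the two projective spaces are a point and $\mathbb P^{3d}$. The product of the classes (9) already pushes forward to codimension $2j$. So in every other factor only the part of degree zero on the Hilbert schemes matters.

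The factor $e(L_1^{[n_1]})$ from Lemma 6 then forces $n_1=0$. Thus $n_2=j$, and $e(L_2^{[j]}\otimes\mathcal O(1))$ may be replaced by $h^j$. Riemann–Roch gives
$$\chi(F_1)=1,\quad\chi(F_2)=2d-1,\quad\chi(F_1,F_2)=-1,\quad\chi(F_2,F_1)=2d-1 .$$
Restricting (8) to a point of $S^{[j]}$, we obtain
$$\frac1{e(N^{\rm vir})}=\frac{x^{-1}(-x)^{2d-1}}{(-t)\,x^{2d-1}}=\frac1{tx}.$$
Moreover,
$$\int_{\mathbb P^{3d}}\frac{h^j}{t(t+h)}=t^{-2d},$$
because $3d-j=2d-2$. Since $u_{j,j}=1$, the contribution is
$$\mathrm{sw}(L_1)\,\mathrm{sw}(L_2)\,t^{-2d}\,\Pi_j .\tag{12}$$

### Conclusion

Exchange the two indices and tensor $\mathcal F$ with $\mathfrak t^{-1}$. This leaves (9) unchanged and replaces $t$ by $-t$ in the computation. Since $2d$ is even, the exchanged loci contribute the same amounts.

Summing (11) and (12) by means of (7), we find
$$0=2\big(\tau+(\tau-1)\tau\big)\,t^{-2d}\,\Pi_j=2\tau^2\,t^{-2d}\,\Pi_j .$$
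Hence $\Pi_j=0$, and Lemma 1 proves Theorem B. ∎

## 7. Proofs of Theorem A and Corollary C

We use the following properties of $t_2$ from [KMP, Ki].

- It is a birational invariant, and it vanishes for surfaces dominated by a ruled surface.
- Its cohomology has dimension $b_2-\rho$, and its Chow group is the Albanese kernel tensored with $\mathbb Q$.
- It vanishes if $\rho=b_2$ and the surface is dominated by a product of curves. Indeed, it is then a finite-dimensional motive with zero cohomology.

*Proof of Theorem A.* We may assume that $S$ is minimal and not ruled, so that $K$ is nef. By $(*)$ and Noether's formula,
$$K^2+b_2=10-4b_1 .$$
Hence $b_1$ is $0$ or $2$. If $b_1=2$, the Albanese map is onto an elliptic curve. Then $b_2\ge\rho\ge2$, which forces $K^2=0$ and $b_2=2$.

If $K^2>0$, we therefore have $b_1=0$ and $\chi(\mathcal O_S)=1$. Theorem B gives $t_2(S)=0$.

If $K^2=0$, we follow [BKL, Kaw]. We have $(b_1,b_2)=(0,10)$ or $(2,2)$. By the classification [BM], $S$ has a genus one fibration $S\to C$. Let $J\to C$ be its relatively minimal Jacobian fibration. Kawabe [Kaw] proves that $S$ and $J$ have isomorphic Chow motives and that $t_2(S)\cong t_2(J)$. In particular, their Betti numbers agree. There are three cases.

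- If the fibration is quasi-elliptic, then $J$ is uniruled.
- If $(b_1,b_2)=(0,10)$, then $C=\mathbb P^1$ and $\chi(\mathcal O_J)=1$. By the canonical bundle formula, $-K_J$ is the class of a fibre, so $J$ is ruled.
- If the fibration is elliptic and $(b_1,b_2)=(2,2)$, its discriminant has degree $12\chi(\mathcal O_J)=0$. So $J\to C$ is smooth and becomes a product after a finite étale cover of $C$. Also $\rho(J)=2=b_2(J)$.

In each case $t_2(J)=0$, and so $t_2(S)=0$.

Thus $\rho=b_2$ and the Albanese kernel is torsion. It is also torsion-free, by Rojtman's theorem [Ro] and its completion in positive characteristic [Mi2]. The Albanese map on zero-cycles is always surjective, so it is an isomorphism. ∎

*Proof of Corollary C.* By Theorem A, divisor classes span $H^2(\overline S,\mathbb Q_\ell(1))$ over the algebraic closure. Taking Galois invariants and norms gives (1).

Over a finite field, the Tate conjecture for a surface is equivalent to the finiteness of its Brauer group [Ta, Mi1]. It is also equivalent to the Birch–Swinnerton-Dyer conjecture for the Jacobian of the generic fibre of a fibration as in the statement [KaT, Ul]. This gives (2).

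For (3), Noether's formula gives $\chi(\mathcal O_S)=1$, and $c_2=3$ gives $b_2=1$. Apply Theorem B. ∎

## 8. A fake projective plane that does not lift

The following example shows that Theorem B reaches surfaces that are not specializations of complex surfaces.

Let $\Gamma\subset PGL_3(\mathbb F_2((t)))$ be a torsion-free lattice acting simply transitively on the vertices of the building. Such a lattice is constructed in [CMSZ]. Mumford's construction, and his computation of the Chern numbers on the special fibre [Mu], apply over $\mathbb F_2((t))$ as they do over $\mathbb Q_2$.

They give a regular projective scheme $\mathcal X$ over $\mathbb F_2[[t]]$ with ample relative dualizing sheaf. Its special fibre is reduced and singular, with normal crossings. Its geometric generic fibre $X$ is smooth, with $c_1^2=3c_2=9$. By [SS], $b_1(X)=0$. So $X$ is a fake projective plane, and Corollary C(3) applies to it.

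**Proposition 8.** *The surface $X$ does not lift to characteristic zero.*

*Proof.* First, $X$ is not defined over $\overline{\mathbb F}_2$. Otherwise, over a finite extension $R'$ of $\mathbb F_2[[t]]$, it would have a smooth model with ample canonical sheaf. But $\mathcal X_{R'}$ has Gorenstein toroidal, hence canonical, singularities, and its canonical sheaf is ample. By uniqueness of canonical models, the two models would be isomorphic. This is impossible, because the special fibre of $\mathcal X$ is singular.

In characteristic zero, fake projective planes are ball quotients by Yau's theorem, and hence rigid by Calabi–Vesentini. Fix a large pluricanonical embedding. Then they form finitely many orbits of the projective linear group $G$ in the Hilbert scheme. Take the closure of these orbits over $\mathbb Z$. Its fibre in characteristic two is $G$-invariant and has dimension at most $\dim G$.

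If $X$ lifted, it would define a geometric point of this fibre. Since $\mathrm{Aut}(X)$ is finite, its orbit would have dimension $\dim G$. The orbit would therefore contain a nonempty open subset of the geometric fibre, and hence an $\overline{\mathbb F}_2$-point. This contradicts the first paragraph. ∎
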